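\documentclass[12pt]{amsart}
\usepackage[letterpaper,centering,text={6in,9in}]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\title[Exact Lagrangians in log Calabi--Yau mirrors]{Exact Lagrangian surfaces in the mirror of a log Calabi--Yau surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which primitive homology classes contain a closed connected embedded exact Lagrangian in the Weinstein four-manifold mirror to an arbitrary log Calabi--Yau surface with maximal boundary. This happens precisely when the corresponding divisor class is zero, a root, or nef up to sign. We also show that every integral curve transverse to the boundary has a mirror exact Lagrangian filling of the same genus, and prove a converse. For toric surfaces these fillings were known from dimer models. Ours are obtained from holomorphic curves, which are selected by minimizing the volume under the Ronkin function and then smoothed using Legendrian weaves.
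\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homological mirror symmetry matches coherent sheaves with objects of a Fukaya category, but in general such an object is only a formal combination of Lagrangians. The subject of this article is the existence of actual submanifolds, when the mirror carries a torus fibration with singularities.

Line bundles are accounted for by sections of the fibration. Pascaleff \cite{P} constructed these sections and computed their Floer products for the projective plane with a conic and a line as boundary, where there is one singular fiber. Hacking and Keating \cite{HK1,HK2} proved homological mirror symmetry, and constructed sections, for any number of singular fibers.

The next case is that of sheaves supported on curves. A line bundle on a curve of genus $g$ should correspond to a Lagrangian surface of genus $g$ with a rank one local system. If this surface is to define an object over $\C$ without any correction, it has to be both embedded and exact. We determine when such a surface exists.

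\subsection{Summary of results}

Let $Y$ be a smooth rational projective surface and $D\in|-K_Y|$ a singular nodal curve. After blowing up nodes of $D$, and up to deformation, $Y$ is the blowup of a toric surface at $m$ distinct smooth points of its boundary. Let $E_1,\dots,E_m$ be the exceptional curves, and let $n_1,\dots,n_m\in\Z^2$ be the primitive generators of the corresponding rays. These vectors are arbitrary, and may be repeated.

The mirror $X$ is obtained from $T^*T^2$ by attaching a Weinstein handle along the conormal lift of a closed geodesic for each $n_j$ \cite{STW,HK1}. It carries an almost toric fibration with $m$ singular fibers. Let $T$ be the zero section, and let $D^\perp\subset\Pic Y$ be the lattice orthogonal to the components of $D$. There is an exact sequence, compatible with intersection forms,
\begin{equation}\label{eq:seq}
0\to\Z[T]\to H_2(X;\Z)\to D^\perp\to0 .
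\end{equation}
In mirror terms, $[T]$ is the class of a point and the second map is $c_1$.

The pair $(Y,D)$ is \emph{generic} if $Y\setminus D$ contains no smooth rational curve. All generic deformations of a pair have the same nef cone \cite[\S2]{GHK}, and we call a class \emph{nef} if it lies in this cone. A \emph{root} is a class in $D^\perp$ of square $-2$ that is orthogonal to an ample class of a generic deformation.

\begin{theorem}\label{thm:closed}
Let $v\in H_2(X;\Z)$ be primitive, with image $\beta\in D^\perp$. The following are equivalent.
\begin{enumerate}
\item $v$ is represented by a closed connected embedded exact Lagrangian with vanishing Maslov class.
\item $v$ is represented by a smoothly embedded closed connected oriented surface of genus $1+v^2/2$.
\item $\beta$ is zero, or $\beta$ is a root, or one of $\pm\beta$ is nef.
\end{enumerate}
\end{theorem}

Every connected oriented Lagrangian has the genus in (2). The theorem therefore says that, in a primitive class, the only obstruction to an exact Lagrangian is one of smooth topology. The main content is that (3) implies (1) when $\beta$ is nef. Note that $\beta$ itself may be divisible.

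For example, take the vectors $(1,0)$, $(1,5)$, $(-2,-5)$. They are the normals of a lattice triangle with primitive edges and two interior points, so $D^\perp$ is generated by the class of a curve of genus two. Thus $H_2(X;\Z)\cong\Z^2$, with $(k,l)^2=2k^2$. This manifold has no Lagrangian sphere, yet for all coprime $k,l$ the class $(k,l)$ contains an exact Lagrangian of genus $k^2+1$.

Curves that meet $D$ correspond to Lagrangians with boundary. Let $\beta\in\Pic Y$ have non-negative degree on each component of $D$, with $\beta\cdot D>0$. For each component, take as many parallel conormal circles as the degree of $\beta$ on it. Together they form a Legendrian link $\Lambda_\beta\subset\partial X$, and it makes sense to speak of a filling of class $\beta$ (see \S\ref{sec:boundary}).

\begin{theorem}\label{thm:fillings}
The following are equivalent.
\begin{enumerate}
\item $\Lambda_\beta$ has a connected embedded exact Lagrangian filling of class $\beta$ with vanishing Maslov class.
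\item $\Lambda_\beta$ has a connected oriented embedded Lagrangian filling of class $\beta$.
\item On some deformation of $(Y,D)$, $\beta$ is the class of an integral curve transverse to $D$.
\end{enumerate}
The genus of the filling is the arithmetic genus of the curve.
\end{theorem}

In the example of \cite{P}, a plane curve of degree $d$ gives a filling of genus $(d-1)(d-2)/2$ with $3d$ boundary components. The theorem applies equally to every other pair, with no bound on the numbers $\beta\cdot E_j$.

The proof rests on the observation that $X$ is modeled on the complex surface $U=Y\setminus D$ with the symplectic form $\im\Omega$, where $\Omega$ is the holomorphic volume form (\S\ref{sec:model}). Holomorphic curves in $U$ are then Lagrangian. We choose the complex structure so that all members of the relevant linear system that avoid $D$ are integral (\S\ref{sec:linear}). Among them we minimize the function
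\[
s\mapsto\int_U\log|s/s_0|\;\Omega\wedge\bar\Omega,
\]
where $s_0$ is a reference section. Its first variation computes the periods of a Liouville form, and so the minimizer is exact (\S\ref{sec:ronkin}). We have no control over the singularities of the minimizer. However, the primitive of the Liouville form turns out to be continuous across them, and this is what is needed to remove them while keeping exactness (\S\ref{sec:smoothing}). The theorems are deduced in \S\S\ref{sec:closed}--\ref{sec:boundary}.

\begin{remark}
By \cite[Theorem 1.1]{HK1}, the derived wrapped Fukaya category of $X$ is the derived category of $Y\setminus D$, for a distinguished complex structure. Rank one local systems on a Lagrangian of genus $g$ from Theorem \ref{thm:closed} thus give pairwise non-isomorphic objects of the latter category, parametrized by $(\C^*)^{2g}$. We expect these to form a cluster chart of a relative Jacobian, up to spherical twists, but we do not prove this. We also leave open whether a non-primitive class can contain a connected exact Lagrangian. Condition (3) of Theorem \ref{thm:closed} remains necessary for such a class.
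\end{remark}

\subsection{Context and related work}

\subsubsection{Exact Lagrangians}
When $D$ is negative definite, $X$ is expected to be the Milnor fiber of a smoothing of a cusp singularity, and this is known for hypersurface cusps; see \cite{HK1}. Keating \cite{Ke1} found exact tori in all non-simple four-dimensional hypersurface Milnor fibers. The exact tori in $X$ that come from mutation are studied in \cite{STW}. Lagrangian spheres mirror to line bundles on $(-2)$-curves are constructed in \cite{HK2}, so the existence of the spheres in Theorem \ref{thm:closed} is not new. Families of higher genus Lagrangians in particular Milnor fibers appear in \cite{Ke2,CS}. These works construct examples, and do not determine the set of classes that occur.

\subsubsection{Tropical curves and dimers}
Tropical curves can be lifted to Lagrangians \cite{Mi,Hi,Wo}, but a general lift is not exact. For $X=T^*T^2$, the existence statement in Theorem \ref{thm:fillings} follows from the bipartite graphs of Goncharov and Kenyon \cite{GK}, through the conjugate Lagrangians of \cite{STWZ}. Those Lagrangians are mirror to line bundles on spectral curves \cite{TWZ}.

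A curve with $\beta\cdot E_j>1$ corresponds to a Lagrangian passing several times over one handle, which that construction does not provide. This is the setting of the reduced Goncharov--Kenyon systems of \cite{BGMS}, whose cluster structure is conjectured there. Theorem \ref{thm:fillings} supplies the surface that should play the role of the conjugate Lagrangian.

\subsubsection{Curves with vanishing real periods}
Plane curves on which $\re(y\,dx)$ is exact are called Boutroux curves \cite{Be}. Eynard and Oukassi \cite{EO} construct them by minimizing an energy, and their use as Lagrangian fillings is discussed in \cite{Ca}. The multiplicative analogs are the exact polynomials of \cite{GM}. The functional that we use was introduced by Kenyon and Okounkov \cite[\S4.4]{KO}, who minimized it among Harnack curves. The local pieces in \S\ref{sec:smoothing} are Legendrian weaves in the sense of Casals and Zaslow \cite{CZ}. Regarding holomorphic curves as Lagrangians, and forcing curves to be integral by a generic choice of periods, are both familiar from the theory of K3 surfaces.

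\section{The interior of a pair as an exact symplectic manifold}\label{sec:model}

\subsection{Coordinates}

Let $\bar Y$ be the toric surface. For each ray of its fan, complete the primitive generator $n$ to an oriented basis of $\Z^2$. This gives coordinates $x=e^{u_1+i\theta_1}$, $y=e^{u_2+i\theta_2}$ on the dense torus, in which the divisor of the ray is $\{x=0\}$. The forms
\[
\Omega=\frac{dx}{x}\wedge\frac{dy}{y},\qquad
\eta=u_1\,d\theta_2-u_2\,d\theta_1,\qquad
\omega=\im\Omega=d\eta
\]
do not depend on the ray. The form $\eta$ identifies $(\C^*)^2$ with the cotangent bundle of $T=\{u=0\}$. The conormal circles associated to $n$ are the Legendrians
\[
\Lambda(n,\psi)=\{u_1=-R,\ u_2=0,\ \theta_2=\psi\},
\]
where $R>0$ is the size of the disk bundle.

Let $c\in(\C^*)^m$ satisfy $c_j\ne c_k$ whenever $j\ne k$ and $n_j=n_k$. Let $Y_c$ be the blowup of $\bar Y$ at the points $p_j=\{x=0,\ y=c_j\}$, in the coordinates of the ray $n_j$. Let $D$ be the proper transform of the toric boundary, and put $U_c=Y_c\setminus D$. The form $\Omega$ is holomorphic and non-degenerate on $U_c$. Near $E_j\setminus D$ we use the coordinates $(x,w)$ defined by
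\[
y=c_je^{xw},\qquad \Omega=dx\wedge dw .
\]

We will take $c_j=e^{i\phi_j}$ with $\phi\in\R^m$. The allowed $\phi$ form the complement of a hyperplane arrangement, and we fix one of its chambers. The manifold $X$ is the completion of the Weinstein domain obtained by attaching handles along the $\Lambda(n_j,\phi_j)$. As $\phi$ moves in the chamber this link changes by a Legendrian isotopy, so $X$ changes by an exact symplectomorphism \cite[Ch.~11]{CE}.

\subsection{The Weinstein structure}

\begin{proposition}\label{prop:model}
For $c_j=e^{i\phi_j}$, the form $\omega$ has a primitive $\lambda$ on $U_c$ with the following properties.
\begin{enumerate}
\item Near $D$, the coefficients of $\lambda$ in a frame of logarithmic one-forms and their conjugates are $O(|\log|\sigma||)$, where $\sigma$ is a local equation of $D$.
\item Each compact subset of $U_c$ lies in a domain $W\subset U_c$ that carries a Weinstein form $\lambda_W$, with $\lambda_W-\lambda$ exact. The domain $W$ is obtained from a disk bundle in $T^*T$ by attaching handles along the $\Lambda(n_j,\phi_j)$, with cores $\{w=0\}$ and cocores $\{x=0\}$.
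\end{enumerate}
\end{proposition}

\begin{proof}
Put $\vartheta_j=\im\log(y/c_j)$ near $p_j$. Let $\chi_j$ be a cutoff function on $\bar Y$ that is supported near $p_j$ and equals $1$ on a smaller neighborhood. Define
\[
\lambda=\eta-\sum_jd(\chi_ju_1\vartheta_j).
\]
Near $p_j$ this is $-\im(\log(y/c_j)\,dx/x)$, which equals $-\im(w\,dx)$ along $E_j\setminus D$. In the other chart of the blowup, with $b=\log(y/c_j)$ and $x=ab$, it equals $-\im(db+b\,da/a)$. So $\lambda$ is smooth on $U_c$, and (1) follows.

For (2), choose a smooth star-shaped region $B\subset\R^2$ whose boundary agrees near each $-n$ with the line $u_1=-1$ in the coordinates of that ray. Put
\[
W_0=\{u\in RB\},\qquad H_j=\{|x|\le e^{-R},\ |w|\le M\}.
\]
When $Me^{-R}$ is small, the $H_j$ are disjoint, and each meets $W_0$ only along $u_1=-R$. Their union with $W_0$ contains any given compact set, if we choose first $M$ and then $R$ large.

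Choose a nondecreasing function $\gamma$ with $\gamma(t)>t$, such that $\gamma(t)=0$ for $t\ge-R$ and $\gamma(t)=t+1$ for $t\le-R-1$. Let $\lambda_W$ be $\eta$ on $W_0$ and $\eta-d(\gamma(u_1)\vartheta_j)$ on $H_j$. Near $E_j$ we have $\lambda_W=\lambda-d\im(xw)$. Hence $\lambda_W$ is smooth and differs from $\lambda$ by an exact form. Its Liouville field on $H_j$ is
\[
(u_1-\gamma)\,\partial_{u_1}+\gamma'\vartheta_j\,\partial_{\theta_2}+u_2\,\partial_{u_2}.
\]
This field decreases $|x|$ where $x\neq0$, and increases $|w|^2=e^{-2u_1}(u_2^2+\vartheta_j^2)$ where $w\neq0$. Its only zero is $x=w=0$, near which it is the standard field of an index two handle. The stable disk is $\{w=0\}$, attached along $\Lambda(n_j,\phi_j)$. Rounding the corners of $W_0\cup\bigcup H_j$ gives $W$.
\end{proof}

Consequently a closed exact Lagrangian in $(U_c,\lambda)$ gives one in $X$. We identify $H_2(X;\Z)$ with $H_2(U_c;\Z)$ for all $\phi$ in the chamber. The second map in \eqref{eq:seq} is then induced by $U_c\subset Y_c$. A class $\beta\in D^\perp$ is determined by the numbers $\beta\cdot E_j$, since the $E_j$ and the components of $D$ generate $\Pic Y_c$.

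\subsection{Periods}

Orient $T$ by $d\theta_1\wedge d\theta_2$, and define
\[
\rho_\phi(v)=-\frac1{4\pi^2}\int_v\Omega .
\]
A class $v$ with image $\beta$ is the sum of $\beta\cdot E_j$ copies of each disk $\{y=c_j,\ |x|\le1\}$ and a chain in $T$. The disks are holomorphic, so $\rho_\phi(v)$ is the normalized area of this chain. In particular it is real, and
\begin{equation}\label{eq:period}
\rho_\phi(v)=\text{const}\pm\frac1{2\pi}\sum_j(\beta\cdot E_j)\,\phi_j ,
\end{equation}
with a sign that does not depend on $v$. Thus $\phi\mapsto\rho_\phi$ is the restriction to our chamber of a surjective affine map from $\R^m$ to
\[
\cA=\{\rho\in\Hom(H_2(X;\Z),\R)\mid\rho(T)=1\}.
\]
We recall that the line bundle of class $\beta$ on $Y_c$ is trivial on $D$ if and only if $\rho_\phi(v)\in\Z$ \cite[Proposition 3.12]{Fr}.

Call $\alpha\in H_2(X;\Z)$ \emph{elementary} if its image is $E_j-E_k$, for some $j\ne k$ with $n_j=n_k$.

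\begin{lemma}\label{lem:twists}
Every elementary class is represented by a Lagrangian sphere. If $\rho\in\cA$ vanishes on no elementary class, then a product of Dehn twists carries $\rho$ to some $\rho_\phi$ with $\phi$ in the chamber. These Dehn twists act on $D^\perp$ by permuting exceptional classes that belong to a common ray.
\end{lemma}

\begin{proof}
Suppose $n_j=n_k$. In the cylinder with coordinates $(u_1,\theta_2)$, take an embedded arc that comes from $u_1=-\infty$ along $\theta_2=\phi_j$ and returns along $\theta_2=\phi_k$. Its preimage in $\{u_2=0\}$ is a Lagrangian cylinder, which agrees with $\{w=0\}$ at each end. Its closure in $U_c$ is therefore an embedded Lagrangian sphere. The class of this sphere is elementary, and its period is $\pm1/2\pi$ times the angle swept out by the arc.

It follows that the image of our chamber in $\cA$ is a chamber of the locally finite arrangement of hyperplanes $\rho(\alpha)=0$, for $\alpha$ elementary. Its walls are given by the spheres that join consecutive phases.

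The Dehn twist in such a sphere acts by $v\mapsto v+(v\cdot\alpha)\alpha$. This transposes $E_j$ and $E_k$, preserves the arrangement, and acts on $\cA$ as a reflection in the wall. The group generated by these reflections is therefore transitive on chambers. Each hyperplane is a wall of some chamber and determines $\alpha$ up to sign, so each elementary class is the image of one of our spheres.
\end{proof}

A permutation of this kind only relabels the points $p_j$. It therefore preserves the sets of nef classes and of roots.

\subsection{Gradings}\label{sec:gradings}

The form $\Omega$ reduces the structure group of $U_c$ to $\mathrm{SL}_2(\C)$. This group is simply connected, so the Lagrangian Grassmannian bundle of $\omega$ has a canonical fiberwise universal cover. Maslov classes are taken with respect to this cover.

The torus $T$ has Maslov class zero, since its tangent planes are constant in the frame dual to $dx/x$, $dy/y$. This property characterizes the grading, because $H^1(X)\to H^1(T)$ is injective. Complex lines form a simply connected $\mathrm{SL}_2(\C)$-orbit in the Lagrangian Grassmannian. We fix a lift of this orbit, and so obtain a grading of every smooth holomorphic curve. Dehn twists preserve exactness and the vanishing of the Maslov class.

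\section{Linear systems of integral curves}\label{sec:linear}

\begin{proposition}\label{prop:linear}
Suppose that the kernel of $\rho_\phi$ on $H_2(X;\Z)$ is $\Z v$, and that the image $\beta$ of $v$ is nonzero. Let $\cL$ be the line bundle of class $\beta$ on $Y_c$, and fix a trivialization of $\cL|_D$.
\begin{enumerate}
\item If $\beta$ is a root, then $U_c$ contains a smooth rational curve of class $\pm v$.
\item If $\beta$ is nef, then the affine space
\[
A=\{s\in H^0(Y_c,\cL)\mid s|_D=1\}
\]
is not empty, and the zero divisor of every $s\in A$ is an integral curve in $U_c$ of class $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
The period of a compact holomorphic curve in $U_c$ vanishes, so its class lies in $\Z v$. We will use the exact sequence
\begin{equation}\label{eq:restrict}
0\to\cL\otimes K\to\cL\to\cO_D\to0 .
\end{equation}

(1) Riemann--Roch gives $\chi(\cL\otimes K)=0$. If neither $\beta$ nor $-\beta$ were effective, then $\cL\otimes K$ would have no $H^0$ and no $H^2$, and hence no $H^1$. Then \eqref{eq:restrict} would give a section of $\cL$, a contradiction. So one of $\pm\beta$ is effective, and $\beta$ cannot be orthogonal to an ample class of $Y_c$. Thus $Y_c$ is not generic, and $U_c$ contains a smooth rational curve. Its class has square $-2$ and lies in $\Z v$, so it is $\pm v$.

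(2) Now $v^2\ge0$, so $U_c$ contains no smooth rational curve, and $\beta$ is nef on $Y_c$. For $s\in A$, each component of the zero divisor has class in $\Z v$. Pairing with an ample class shows that these multiples of $v$ are positive and that their sum, with multiplicities, is $v$. So the divisor is integral.

It remains to find a point of $A$. If $\beta^2>0$, then $H^1(\cL\otimes K)=0$ by Kawamata--Viehweg vanishing, and we use \eqref{eq:restrict}.

Suppose $\beta^2=0$. Write $\cL=\cL_0^{k}$, with $\cL_0$ of primitive class $\beta_0$ and $k\ge1$. The hypothesis on $\rho_\phi$ shows that $\cL_0|_D$ has order exactly $k$. Contracting a $(-1)$-curve orthogonal to $\beta_0$ gives another surface with a nodal anticanonical cycle. The bundle $\cL_0$ descends, and the order of its restriction to the cycle is unchanged. We may therefore assume that there is no such curve. Then the Hodge index theorem and adjunction show that every irreducible curve $\Gamma$ with $\beta_0\cdot\Gamma=0$ has $K\cdot\Gamma\ge0$.

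By Riemann--Roch there is a divisor $G\in|\cL_0|$. Its components are orthogonal to $\beta_0$, and $K\cdot G=0$, so they are orthogonal to $K$ as well. If $G$ is disjoint from $D$, we are done.

Otherwise $G$ contains $D$, since $\cL_0$ has degree zero on each component of the connected curve $D$. Then $D^2=D\cdot\beta_0=0$, so $D$ is a positive multiple of $\beta_0$. As $G-D$ is effective, $\cL_0=\cO(D)$. For $0<l<k$ the bundle $\cO_D(lD)$ is nontrivial of multidegree zero, and so has no cohomology. By induction $H^1(\cO((k-1)D))=0$, and \eqref{eq:restrict} again gives a point of $A$.
\end{proof}

\section{The volume under the Ronkin function}\label{sec:ronkin}

A holomorphic curve in $U_c$ is Lagrangian for $\omega$. For singular curves we need the following strong form of exactness.

\begin{definition}
A compact reduced curve $C\subset U_c$ is \emph{exact} if there is a continuous function $f:C\to\R$ with $df=\lambda$ on the smooth locus of $C$.
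\end{definition}

In particular $f$ takes the same value on all branches through a singular point.

\begin{proposition}\label{prop:exact}
In the situation of Proposition \ref{prop:linear}(2), the zero divisor of some $s\in A$ is exact.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Existence of a minimum}

On the dense torus, a section $s\in A$ is a Laurent polynomial $P$. Its zero divisor in $\bar Y$ meets the toric boundary only at the points $p_j$, and its restriction to the boundary is the same for all $s$. So the Newton polygon and the edge polynomials of $P$ do not depend on $s$. The roots of the edge polynomials are among the $c_j$, which have modulus one. Hence all vertex coefficients have the same modulus, which we normalize to be one.

The Ronkin function of $P$ is
\[
N_P(u)=\frac1{4\pi^2}\int_{T}\log|P(e^{u+i\theta})|\,d\theta_1d\theta_2 .
\]
It is convex, and it is affine on each component of the complement of the amoeba of $P$ \cite{PR}. Where the monomial of a vertex $\nu$ dominates, it equals $\langle\nu,u\rangle$. Therefore $N_P\ge h$, where $h(u)=\max_\nu\langle\nu,u\rangle$. We define
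\[
V(s)=\int_{\R^2}(N_P-h)\,du_1du_2\ \ge0 .
\]

\begin{lemma}
The function $V$ is finite and attains its minimum on $A$.
\end{lemma}

\begin{proof}
The zero divisor of $s$ is compact in $U_c$. So outside a large disk, its amoeba lies in the tentacles $\{u_1\le0,\ |u_2|\le Me^{u_1}\}$ of the rays $n_j$, for some $M$. These have finite area. Each component of the complement of the disk and the tentacles contains points where a vertex monomial dominates, so $N_P=h$ there. The triangle inequality shows that $N_P-h$ is bounded. Thus $V$ is finite.

The function $\log|P|$ depends continuously on $P\ne0$ as an element of $L^1_{\mathrm{loc}}$. Hence the integral of $N_P-h$ over any disk is continuous in $s$. As the supremum of these integrals, $V$ is lower semicontinuous. By homogeneity and compactness, the integral of $N_P$ over the unit disk is at least $\pi\log\|P\|$ minus a constant. So $V\to\infty$ at infinity in $A$.
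\end{proof}

\subsection{The first variation}

Let $s$ minimize $V$, and let $C$ be its zero divisor. Let $d\mu=\frac14\Omega\wedge\bar\Omega=du_1\,d\theta_1\,du_2\,d\theta_2$. We do not know that $V$ is differentiable at $s$, but a one-sided estimate suffices.

\begin{lemma}\label{lem:variation}
Let $\Theta\in H^0(Y_c,K+C)$. If $\Theta\wedge\bar\Omega$ is integrable, then $\int_{U_c}\Theta\wedge\bar\Omega=0$.
\end{lemma}

\begin{proof}
Write $\Theta=F\Omega$. The rational function $F$ vanishes on $D$ and has at most a simple pole along $C$. So $(1+tF)s\in A$ for all $t\in\C$. The function $\log|1+tF|$ is $\mu$-integrable, since it is $O(|\sigma|)$ near $D$. By Fubini's theorem,
\[
0\le4\pi^2\bigl(V((1+tF)s)-V(s)\bigr)=\int\log|1+tF|\,d\mu .
\]
For every $z\in\C$ we have $\log|1+z|\le\re z+\min(|z|^2/2,\,2|z|)$. Since $F$ is integrable, dominated convergence bounds the right side by
\[
\re\Bigl(t\int F\,d\mu\Bigr)+o(|t|).
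\]
The argument of $t$ is arbitrary, so $\int F\,d\mu=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
Blow up points over the singularities of $C$ to obtain $\tilde Y\to Y_c$, on which the reduced preimage $Z$ of $C$ has simple normal crossings. Let $\tilde C\subset Z$ be the proper transform. Let $\alpha$ be a one-form on $\tilde C$ of one of two kinds:
\begin{enumerate}
\item[(a)] $\alpha$ is holomorphic;
\item[(b)] the only poles of $\alpha$ are simple, with residues $1$ and $-1$, at points $q,q'$ lying over the same point of $C$.
\end{enumerate}
In either case $\alpha$ extends to a section of the dualizing sheaf of $Z$. For (b) we use a chain of exceptional curves joining $q$ to $q'$. Since $H^1(\tilde Y,K)=0$, this section is the residue of a two-form $\Theta\in H^0(\tilde Y,K+Z)$, which descends to a section of $K+C$ on $Y_c$.

The forms $\Theta$ and $\Omega$ have logarithmic poles on the disjoint divisors $Z$ and $D$ of $\tilde Y$. Hence $\Theta\wedge\bar\Omega$ is integrable. Now $\bar\Omega=\Omega-2i\,d\lambda$ and $\Theta\wedge\Omega=0$, so Lemma \ref{lem:variation} gives
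\[
\int\Theta\wedge d\lambda=0 .
\]

We integrate by parts. Near $D$, use cutoff functions whose differentials are uniformly bounded in a logarithmic frame. In that frame $\Theta$ is $O(|\sigma|)$ and $\lambda$ is $O(|\log|\sigma||)$. The function $|\sigma\log|\sigma||$ is $\mu$-integrable, so $D$ makes no contribution. Each component of $Z$ contributes $\pm2\pi i\int\operatorname{Res}\Theta\wedge\lambda$. The pullback of $\lambda$ to an exceptional curve is zero. We conclude that
\[
\int_{\tilde C}\alpha\wedge\lambda=0 .
\]

The pullback of $\lambda$ to $\tilde C$ is a smooth closed real form. By (a), its class is orthogonal to all holomorphic forms, and hence also to their conjugates. So it equals $df$ for a smooth function $f$ on $\tilde C$. For $\alpha$ as in (b), Stokes' theorem gives
\[
0=\int_{\tilde C}\alpha\wedge df=\pm2\pi i\,(f(q)-f(q')).
\]
Thus $f$ descends to a continuous function on $C$.
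\end{proof}

\section{Smoothing an exact curve}\label{sec:smoothing}

\begin{proposition}\label{prop:smoothing}
Let $C\subset U_c$ be an integral exact curve. There is a closed connected oriented embedded exact Lagrangian $L\subset U_c$, with vanishing Maslov class, that is homologous to $C$ and agrees with $C$ outside arbitrarily small neighborhoods of its singular points.
\end{proposition}

The construction is local at each singular point. We describe $C$ there by a multivalued generating function, change this function near the origin so that it defines a smooth surface, and then rescale it to remove the double points.

\subsection{The front of a singularity}

Choose holomorphic coordinates $(z,p)$ centered at the singular point, with $\Omega=i\,dp\wedge dz$, such that no branch of $C$ is tangent to $\{z=0\}$. Then $\omega=d\lambda_0$, where $\lambda_0=\re(p\,dz)$ is the tautological form of $T^*\C$. Write $z=re^{it}$.

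Fix a small $r_1$, and work in a bidisk $\{r\le r_0,\ |p|\le r_1\}$ with $r_0$ much smaller than $r_1$. There $C$ is given by $d$ distinct Puiseux series $p_k(z)=O(|z|)$, where $d$ is the multiplicity. Put $\Phi_k=\int_0^zp_k\,dz$. Then $C$ is the graph of the differential of the multivalued function $\re\Phi$.

In general, the graph of the differential of a multivalued function has a double point exactly where a difference $\delta$ of two branches has a critical point. We say that the function is \emph{expanding} on a region if every such difference satisfies
\begin{equation}\label{eq:expanding}
\partial_t\delta=0\ \Longrightarrow\ \delta\,\partial_r\delta>0 .
\end{equation}
By a \emph{front} we mean a $d$-valued function on the circle for which no difference $\delta$ has a common zero with $\partial_t\delta$. After a small perturbation, the crossings of a front spell a positive word in the braid generators $\sigma_1,\dots,\sigma_{d-1}$. Two fronts whose words differ by braid relations are joined by a path of fronts, since such a path may pass through triple crossings. Let $\Delta$ denote the positive half twist.

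\begin{lemma}\label{lem:braid}
For $r_0$ small, $\re\Phi$ is expanding on $0<r\le r_0$. Its restriction to each circle is a front whose word can be changed by braid relations into $\Delta^2\mathbf b$, with $\mathbf b$ a positive word.
\end{lemma}

\begin{proof}
A difference $\Psi=\Phi_k-\Phi_l$ is a Puiseux series with leading exponent $a\ge2$. So $z\Psi'=(a+o(1))\Psi$. For $\delta=\re\Psi$ we have
\[
\partial_t\delta=-\im(z\Psi'),\qquad r\,\partial_r\delta=\re(z\Psi').
\]
If $\partial_t\delta=0$, then $z\Psi'$ is real and nonzero, and $\delta$ has the same sign. This proves \eqref{eq:expanding}.

On a circle, the points $\Phi_k(re^{it})\in\C$ trace out a braid, whose diagram is the front. All their differences rotate counterclockwise with angular speed greater than one. The differences of the points $e^{-it}\Phi_k(re^{it})$ therefore still rotate counterclockwise, and these points trace out a positive braid $\mathbf b$. The first braid equals $\Delta^2\mathbf b$. By Garside's theorem \cite{Ga}, positive words that represent the same braid are related by braid relations through positive words.
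\end{proof}

\subsection{Filling in the disk}

We construct a $d$-valued function $G$ on $\{r\le r_0\}$ that equals $\re\Phi$ for $r\ge r_0/2$ and has the branches $G_k=kr\cos t$ for $r\le r_0/4$. The latter function is expanding for $r>0$, and its word is $\Delta^2$.

In the middle annulus we use a path of fronts, with finitely many transitions of the following kind. Near a point $(r_*,t_*)$, two adjacent branches are
\begin{equation}\label{eq:branch}
\text{const}\pm\re\zeta^{3/2},\qquad\zeta=(r-r_*)+i(t-t_*),
\end{equation}
and the other branches have different heights. The function $\re\zeta^{3/2}$ vanishes on three rays, two pointing toward larger $r$ and one toward smaller $r$. So as $r$ decreases, this transition replaces $\sigma_k^2$ by $\sigma_k$.

The braid $\Delta^2$ has a positive word ending in any given generator. One transition and some braid relations therefore change $\Delta^2\sigma_k\mathbf b'$ into $\Delta^2\mathbf b'$. By Lemma \ref{lem:braid}, repeating this step joins the outer front to the inner one. This defines $G$.

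The parameter $\zeta^{1/2}$ shows that the one-jet of \eqref{eq:branch} is a smooth Legendrian surface. Moreover the pair \eqref{eq:branch} is expanding for $\zeta\ne0$. Indeed, $\partial_t\re\zeta^{3/2}$ vanishes only on the ray $\zeta>0$, where $\re\zeta^{3/2}=(r-r_*)^{3/2}$.

\subsection{Removing the double points}

\begin{proof}[Proof of Proposition \ref{prop:smoothing}]
Consider the pairs of distinct sheets of $G$ over points of the middle annulus at which $\partial_t\delta=0$. After removing small neighborhoods of the branch points on the pairs \eqref{eq:branch}, they form a compact set on which $\delta\ne0$. So there is a constant $Q$ with $|\partial_r\delta|<Q|\delta|$ on this set.

Choose a smooth nondecreasing function $\kappa(r)>0$ such that:
\begin{itemize}
\item $\kappa$ is constant near $0$, and $\kappa=1$ near $r_0$;
\item $\kappa'/\kappa\ge Q$ on $[r_0/4,r_0/2]$;
\item $\kappa'\le3/r_0$ on $[r_0/2,r_0]$;
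\item $\kappa$ and $\kappa'$ are so small on $[0,r_0/2]$ that $|d(\kappa G)|<r_1$ there.
\end{itemize}
On the outer annulus we have $G=O(r_0^2)$ and $dG=O(r_0)$, so $d(\kappa G)=O(r_0)$. Thus for $r_0$ small, the graph of $d(\kappa G)$ lies in the bidisk. It agrees with $C$ near the boundary.

Multiplication by $\kappa$ is a contactomorphism of the one-jet space, so this graph is a smooth immersed Lagrangian. A double point with $r>0$ would give
\[
\partial_t\delta=0,\qquad\partial_r\delta+(\kappa'/\kappa)\,\delta=0 .
\]
This is impossible on the compact set above, by the choice of $Q$. It is impossible elsewhere by \eqref{eq:expanding}. Near $r=0$ the branches are linear, with distinct slopes. So the graph is embedded.

Let $L$ be the result of making this replacement at each singular point. Each new piece is a branched cover of a disk. It is therefore oriented compatibly with $C$, and each of its components reaches the boundary. Since $C$ is irreducible, $L$ is connected. It is homologous to $C$ because the bidisks are contractible.

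On a bidisk write $\lambda=\lambda_0+dS$. The primitive of $\lambda$ on $C$ is $f=\re\Phi+S+\text{const}$. The constant is the same on all branches, because $f$ is continuous at the singular point. Hence $\kappa G+S+\text{const}$ extends $f$ over the new piece, and $L$ is exact.

Away from finitely many points, the tangent planes of the new piece are transverse to the fibers of $T^*\C$. The set of Lagrangian planes with this property is contractible, and it meets the set of complex lines in a connected set. So the grading of \S\ref{sec:gradings} extends from $C$ to the complement of finitely many points in $L$. The Maslov class of $L$ therefore vanishes.
\end{proof}

\section{Closed Lagrangians}\label{sec:closed}

In Theorem \ref{thm:closed}, (1) implies (2) because the normal bundle of a Lagrangian is its cotangent bundle. The other implications are Propositions \ref{prop:existence} and \ref{prop:obstruction}.

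\subsection{Existence}

\begin{proposition}\label{prop:existence}
Condition (3) of Theorem \ref{thm:closed} implies condition (1).
\end{proposition}

\begin{proof}
If $\beta=0$, we take the zero section. If $v$ is elementary, we use Lemma \ref{lem:twists}. Assume that neither is the case. Changing the sign of $v$ if necessary, $\beta$ is nef or a root.

The set $\{\rho\in\cA\mid\rho(v)=0\}$ is an affine hyperplane. Since $v$ is primitive and $\rho(T)=1$, a very general point $\rho$ of it has kernel exactly $\Z v$. In particular $\rho$ vanishes on no elementary class. After applying a product of Dehn twists to $v$ and $\rho$, we may assume by Lemma \ref{lem:twists} that $\rho=\rho_\phi$.

If $\beta$ is a root, Proposition \ref{prop:linear}(1) gives a Lagrangian sphere in $U_c$ of class $\pm v$. If $\beta$ is nef, Propositions \ref{prop:linear}(2) and \ref{prop:exact} give an integral exact curve of class $v$, and Proposition \ref{prop:smoothing} gives the required Lagrangian in $U_c$. We transfer it to $X$ by Proposition \ref{prop:model}, and undo the Dehn twists.
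\end{proof}

\begin{remark}\label{rem:signs}
For non-elementary $v$ with $\beta\ne0$, the proof shows that one of $\pm\beta$ is the class of a compact curve in $U_c$, after a permutation of the $E_j$. Hence the numbers $\beta\cdot E_j$ are all non-negative or all non-positive.
\end{remark}

\subsection{The obstruction}

We use the adjunction inequality of Li and Liu \cite[Theorem E]{LL}. Let $\Sigma$ be a smoothly embedded closed connected oriented surface of genus $g\geq1$ in a closed symplectic four-manifold with $b^+=1$. If $\Sigma^2\ge0$ and $\Sigma$ has positive symplectic area, then
\[
2g-2\ge\Sigma^2+K\cdot\Sigma .
\]
It is standard to combine this inequality with reflections in $(-1)$-curves, as follows.

\begin{lemma}\label{lem:adjunction}
Let $(Y,D)$ be generic. Suppose that a class $\xi$ has $\xi^2\ge0$, positive degree with respect to an ample class, and non-negative degree on the components of $D$. If $\xi$ is represented by a smoothly embedded connected surface of genus $g\ge1$, with $2g-2=\xi^2+K\cdot\xi$, then $\xi$ is nef.
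\end{lemma}

\begin{proof}
By the Hodge index theorem, $\xi$ is non-negative on curves of non-negative square. On a generic pair, a curve of negative square is a component of $D$ or a $(-1)$-curve $E$. The reflection
\[
\xi\mapsto\xi'=\xi+2(\xi\cdot E)E
\]
is induced by an orientation-preserving diffeomorphism, and it preserves each half of the positive cone. The inequality for $\xi'$ reads
\[
2g-2\ge\xi^2+K\cdot\xi-2\,\xi\cdot E .
\]
Hence $\xi\cdot E\ge0$.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Suppose that a nonzero class $\beta\in D^\perp$ is represented by a smoothly embedded closed connected oriented surface in $Y\setminus D$ of genus $1+\beta^2/2$. Then $\beta$ is a root, or one of $\pm\beta$ is nef.
\end{proposition}

\begin{proof}
Deformations of the pair are smoothly trivial, so we may assume that it is generic. If $\beta^2\ge0$, then one of $\pm\beta$ has positive degree, and Lemma \ref{lem:adjunction} applies.

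Otherwise the surface is a sphere of square $-2$. The smooth Dehn twist in this sphere acts by the reflection $s_\beta$, which fixes $K$ and the components of $D$. Let $H$ be a very ample class whose smooth members have positive genus. The image of such a member under the twist satisfies the hypotheses of Lemma \ref{lem:adjunction}, so $s_\beta H$ is nef. Then $H+s_\beta H$ is ample and orthogonal to $\beta$.
\end{proof}

This completes the proof of Theorem \ref{thm:closed}.

\section{Lagrangians with boundary}\label{sec:boundary}

Let $\beta$ be as in Theorem \ref{thm:fillings}, and put $k=\beta\cdot D$. For each ray $n$, with corresponding component $D_n$ of $D$, choose $\beta\cdot D_n$ circles $\Lambda(n,\psi)$. Their phases are distinct from one another and from those of the handles on that ray, and are otherwise arbitrary. The union of these circles is $\Lambda_\beta$. A filling is a compact Lagrangian with boundary $\Lambda_\beta$ that is conical near its boundary.

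Attach $k$ further handles along $\Lambda_\beta$. The result $X'$ is the mirror of the pair $(Y',D')$ obtained by blowing up $k$ further boundary points, with exceptional curves $E'_1,\dots,E'_k$. Our choice of circles determines a chamber of phases for $X'$. Put
\[
\beta'=\beta-\sum_lE'_l\ \in\ (D')^\perp .
\]
An oriented filling has \emph{class $\beta$} if its union with the cores of the new handles represents a lift of $\beta'$. Every lift $v'$ of $\beta'$ is primitive, since $\beta'\cdot E'_l=1$. Also $1+(\beta')^2/2$ is the arithmetic genus of $\beta$, which proves the last assertion of the theorem.

\begin{proof}[Proof of Theorem \ref{thm:fillings}]
Clearly (1) implies (2). Consider the condition
\begin{center}
$(*)$\quad $\beta'$ is a root, or one of $\pm\beta'$ is nef.
\end{center}
We show that each of (2) and (3) implies $(*)$, and that $(*)$ implies both (1) and (3).

Given (2), cap off the filling with the new cores and apply Proposition \ref{prop:obstruction}. Given (3), replace the singular points of the curve by their Milnor fibers. By a small smooth isotopy, make its intersections with $D$ general points of $D$. Blow these points up. The proper transform is a smooth connected surface in $Y'\setminus D'$, of class $\beta'$ and genus $1+(\beta')^2/2$. Proposition \ref{prop:obstruction} applies again.

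Now assume $(*)$, and fix a lift $v'$. Suppose first that $v'$ is not elementary. By Remark \ref{rem:signs}, $\beta'$ has non-negative degree on all $m+k$ exceptional curves. Choose a ray that carries one of the new handles, and increase all phases on that ray by the same amount. This motion stays in the chamber, and by \eqref{eq:period} it changes $\rho_\phi(v')$ at a constant nonzero rate. So the hyperplane $\rho(v')=0$ meets the image of the chamber. We may therefore choose $\phi$ in the chamber with $\ker\rho_\phi=\Z v'$, without using any Dehn twist.

Propositions \ref{prop:linear} and \ref{prop:exact} give an integral exact curve $C\subset Y'\setminus D'$ of class $\pm\beta'$. The sign is positive, since $C\cdot E'_l\ge0$. Thus $C$ meets each $E'_l$ transversely in one smooth point. Its image under the contraction of the $E'_l$ is the curve required in (3).

Let $L'$ be the smoothing of $C$ from Proposition \ref{prop:smoothing}. For $M$ large and $\epsilon$ small, its intersection with the region $\{|x|\le\epsilon,\ |w|\le M\}$ around $E'_l$ is a single graph over the $x$-disk. Viewing $w$ as the cotangent coordinate, this is the graph of the differential of a function vanishing at $x=0$. Cut this function off so that it vanishes near $x=0$. The differential remains bounded independently of $\epsilon$, so the graph stays in the region if $M$ was large enough. After this change $L'$ is still embedded and exact, its Maslov class is unchanged, and it agrees with $\{w=0\}$ near $E'_l$.

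If instead $v'$ is elementary, then $k=1$ and $\beta=E_j$ for some $j$, so (3) holds. We take $L'$ to be a sphere from the proof of Lemma \ref{lem:twists} that joins the two phases. It already agrees with $\{w=0\}$ near $E'_1$.

In both cases, for $R$ large, $L'$ meets each new handle of the domain of Proposition \ref{prop:model} exactly in its core. Removing these handles leaves a connected embedded exact filling of class $\beta$ with vanishing Maslov class. Finally, moving the phases back within the chamber is a Legendrian isotopy of the attaching circles together with $\Lambda_\beta$. It carries this filling to a filling of the given link.
\end{proof}

\begin{thebibliography}{STWZ}

\bibitem[BGMS]{BGMS} M.~Bershtein, P.~Gavrylenko, A.~Marshakov and M.~Semenyakin, \emph{Cluster reductions, mutations, and $q$-Painlev\'e equations}, arXiv:2411.00325.

\bibitem[Be]{Be} M.~Bertola, \emph{Boutroux curves with external field: equilibrium measures without a minimization problem}, arXiv:0705.3062.

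\bibitem[CS]{CS} O.~Capovilla-Searle, \emph{Exact Lagrangian tori in symplectic Milnor fibers constructed with fillings}, arXiv:2201.03081.

\bibitem[Ca]{Ca} R.~Casals, \emph{Algebraic and geometric aspects of Demazure weaves}, arXiv:2611.17155.

\bibitem[CZ]{CZ} R.~Casals and E.~Zaslow, \emph{Legendrian weaves: $N$-graph calculus, flag moduli and applications}, Geom. Topol. \textbf{26} (2022).

\bibitem[CE]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem[EO]{EO} B.~Eynard and S.~Oukassi, \emph{Existence of Boutroux curves, $g$-functions and spectral networks from Newton's polygon}, arXiv:2411.11608.

\bibitem[Fr]{Fr} R.~Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

\bibitem[Ga]{Ga} F.~A.~Garside, \emph{The braid group and other groups}, Quart. J. Math. \textbf{20} (1969).

\bibitem[GK]{GK} A.~Goncharov and R.~Kenyon, \emph{Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

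\bibitem[GHK]{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. \textbf{151} (2015).

\bibitem[GM]{GM} A.~Guilloux and J.~March\'e, \emph{Volume function and Mahler measure of exact polynomials}, arXiv:1804.01395.

\bibitem[HK1]{HK1} P.~Hacking and A.~Keating, \emph{Homological mirror symmetry for log Calabi--Yau surfaces}, with an appendix by W.~Lutz, arXiv:2005.05010.

\bibitem[HK2]{HK2} P.~Hacking and A.~Keating, \emph{Symplectomorphisms of some Weinstein 4-manifolds}, arXiv:2112.06797.

\bibitem[Hi]{Hi} J.~Hicks, \emph{Tropical Lagrangians in toric del-Pezzo surfaces}, arXiv:2008.07197.

\bibitem[Ke1]{Ke1} A.~Keating, \emph{Lagrangian tori in four-dimensional Milnor fibres}, arXiv:1405.0744.

\bibitem[Ke2]{Ke2} A.~Keating, \emph{Families of monotone Lagrangians in Brieskorn--Pham hypersurfaces}, arXiv:2002.00286.

\bibitem[KO]{KO} R.~Kenyon and A.~Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. \textbf{131} (2006).

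\bibitem[LL]{LL} T.-J.~Li and A.~Liu, \emph{Symplectic structure on ruled surfaces and a generalized adjunction formula}, Math. Res. Lett. \textbf{2} (1995).

\bibitem[Mi]{Mi} G.~Mikhalkin, \emph{Examples of tropical-to-Lagrangian correspondence}, Eur. J. Math. \textbf{5} (2019).

\bibitem[P]{P} J.~Pascaleff, \emph{Floer cohomology in the mirror of the projective plane and a binodal cubic curve}, arXiv:1109.3255.

\bibitem[PR]{PR} M.~Passare and H.~Rullg{\aa}rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. \textbf{121} (2004).

\bibitem[STW]{STW} V.~Shende, D.~Treumann and H.~Williams, \emph{On the combinatorics of exact Lagrangian surfaces}, arXiv:1603.07449.

\bibitem[STWZ]{STWZ} V.~Shende, D.~Treumann, H.~Williams and E.~Zaslow, \emph{Cluster varieties from Legendrian knots}, Duke Math. J. \textbf{168} (2019).

\bibitem[TWZ]{TWZ} D.~Treumann, H.~Williams and E.~Zaslow, \emph{Kasteleyn operators from mirror symmetry}, arXiv:1810.05985.

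\bibitem[Wo]{Wo} C.~Woodward, \emph{Holomorphic disks and tropical Lagrangians}, arXiv:2604.27079.

\end{thebibliography}

\end{document}
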